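\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\gw}{\underline{c}}
\newcommand{\semb}{\overset{\mathrm s}{\hookrightarrow}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\vol}{\operatorname{vol}}
\def\eps{{\varepsilon}}

\begin{document}

\title{On the Number of Hyperplanes in a Symplectic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Haim-Kislev, Hind and Ostrover found finite families of pairwise disjoint symplectic hyperplanes of codimension two which meet every symplectic ball of radius $\delta$ in the unit ball. We show that the smallest such family has order $\delta^{-3}$ members, with constants independent of the dimension. For parallel hyperplanes the optimal order is $\delta^{-4}$, for every symplectic capacity. We also confirm the expected limit of the Gromov width of the complement of a fine grid, and show that removing finitely many parallel hyperplanes from a ball leaves the volume as the only embedding obstruction.
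\end{abstract}

\section{Introduction and Results}

Let $B^{2n}(r)$ be the open ball of radius $r$ in $\R^{2n}\simeq\C^n$, equipped with the form $\omega=\sum dx_j\wedge dy_j$, and let $Z^{2n}(r)=B^2(r)\times\R^{2n-2}$. By Gromov's theorem~\cite{gromov}, there is no symplectic embedding $B^{2n}(1)\semb Z^{2n}(\delta)$ for $\delta<1$. This rigidity can be destroyed by deleting a set of measure zero. Biran~\cite{biran} discovered Lagrangian sets whose complements contain only small balls, and Sackel, Song, Varolgunes and Zhu~\cite{SSVZ} asked how much must be deleted from a ball before it fits into a thin cylinder.

Throughout, $n>1$, and a \emph{hyperplane} is an affine subspace of $\R^{2n}$ of real codimension two. Haim-Kislev, Hind and Ostrover~\cite[Theorem~1.3]{HHO} proved that for every $\delta>0$ one can delete finitely many pairwise disjoint \emph{symplectic} hyperplanes from $B^{2n}(1)$ so that the rest embeds into $Z^{2n}(\delta)$. They called such sets \emph{symplectic barriers}. Their theorem does not say how large a barrier has to be.

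\begin{ques}\label{question}
How many pairwise disjoint symplectic hyperplanes are needed to intersect every symplectic image of $B^{2n}(\delta)$ in $B^{2n}(1)$?
\end{ques}

The known quantitative results are phrased in the following terms.

\begin{definition}
A \emph{symplectic capacity} $c$ is an invariant of symplectic $2n$-manifolds which is monotone under symplectic embeddings, scales linearly with the form, and equals $\pi$ on $B^{2n}(1)$ and on $Z^{2n}(1)$. Every capacity lies between the Gromov width and the cylindrical capacity,
\[
\gw(M)=\sup\{\pi r^2: B^{2n}(r)\semb M\},\qquad
\overline c(M)=\inf\{\pi r^2: M\semb Z^{2n}(r)\}.
\]
The \emph{K\"ahler angle} of a hyperplane with orthonormal normals $n_1,n_2$ is $\kappa=|\omega(n_1,n_2)|\in[0,1]$. The hyperplane is symplectic exactly when $\kappa>0$.
\end{definition}

In~\cite{HHO2} it is shown that the complement of one linear hyperplane in $B^{2n}(1)$ has capacity $\pi(1+\kappa)/2$. It is also shown there that the Hofer--Zehnder and cylindrical capacities of the complement of a grid of parallel hyperplanes tend to $\pi\kappa$ as the grid gets finer. The same limit was suspected for the Gromov width, for which a lower bound within $0.07\pi$ of this value was obtained. In dimension four, Opshtein and Schlenk~\cite{OS} treated Lagrangian products of planar grids. Their Theorem~2 implies that order $\delta^{-2}$ Lagrangian planes suffice, but these planes cross one another.

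\medskip

Our main result answers Question~\ref{question} up to an absolute constant factor.

\begin{theorem}\label{main}
Let $n>1$ and $0<\delta\le1$.
\begin{enumerate}
\item[(i)] There is a union $\Sigma$ of at most $10^5\,\delta^{-3}$ pairwise disjoint symplectic hyperplanes such that $\gw(B^{2n}(1)\setminus\Sigma)<\pi\delta^2$.
\item[(ii)] If $\Sigma$ is a union of at most $10^{-6}\,\delta^{-3}$ pairwise disjoint symplectic hyperplanes, then $B^{2n}(\delta)\semb B^{2n}(1)\setminus\Sigma$.
\end{enumerate}
\end{theorem}

The barriers of~\cite{HHO,HHO2} consist of parallel hyperplanes. The next theorem shows that no such configuration reaches the optimal order.

\begin{theorem}\label{parallel}
Let $n>1$, $N\ge1$ and $0<\kappa\le1$. Every union $\Sigma$ of at most $N$ parallel hyperplanes of K\"ahler angle $\kappa$ satisfies
\[
\gw(B^{2n}(1)\setminus\Sigma)\ \ge\ \pi\max\Big\{\kappa,\ \frac1{12\sqrt N}\Big\},
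\]
and some such union satisfies
\[
\overline c(B^{2n}(1)\setminus\Sigma)\ \le\ \pi\kappa\Big(1+\frac5{\kappa\sqrt N}\Big)^2 .
\]
\end{theorem}

For $\kappa=N^{-1/2}$ the upper bound is $36\pi/\sqrt N$. Thus, for every capacity $c$, the least number of parallel symplectic hyperplanes giving $c(B^{2n}(1)\setminus\Sigma)<\pi\delta^2$ has order $\delta^{-4}$. Keeping $\kappa$ fixed instead, we see that every capacity of the complement of a fine grid tends to $\pi\kappa$. This settles the case left open in~\cite{HHO2}.

With no restriction on the number of hyperplanes, the cylinder in~\cite[Theorem~1.3]{HHO} can be replaced by any connected target of larger volume. For Lagrangian planes in dimension four, the analogous statement is~\cite[Theorem~3]{OS}.

\begin{theorem}\label{volume}
Let $M$ be a connected symplectic manifold of dimension $2n>2$ with $\vol M>\vol B^{2n}(1)$. Then $B^{2n}(1)\setminus\Sigma\semb M$ for some finite union $\Sigma$ of parallel symplectic hyperplanes.
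\end{theorem}

\noindent{\bf Idea of the proof:}
The exponent $3$ comes from a box of size $\delta^2\times1$ in the $z_1$-plane and of radius $\delta$ in the other directions. Disjointness forces the hyperplanes into one of two special positions. In these positions a hyperplane either meets a random box with probability $O(\delta^3)$, or can be straightened by a Hamiltonian isotopy so that it only punctures a planar factor of the box. Punctures do not obstruct balls, and this gives Theorem~\ref{main}(ii).

For (i), we slice the ball at levels of $x_1$ spaced about $\delta^2$ apart. We cut alternate slices into columns and into rows of width about $\delta$, using disjoint Lagrangian planes. This is a product of grids as in~\cite{OS} whose crossing planes have been pulled apart, so the embeddings of~\cite{OS} are no longer available. Instead, a ball which avoids the planes carries a sheaf, and on neighboring slices this sheaf splits into columns and into rows. Comparing the two splittings bounds the radius. Finally, we tilt the planes to make them symplectic.

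\begin{remark}
Theorem~\ref{main}(i) concerns the Gromov width only. For the cylindrical capacity our results place the optimal number between the orders $\delta^{-3}$ and $\delta^{-4}$, and we do not determine it. In Theorem~\ref{main}(ii), disjointness is used in all of $\R^{2n}$, and not only inside the ball.
\end{remark}

\noindent{\bf Structure of the paper:}
Section~\ref{sec-main} proves Theorem~\ref{main}, assuming two lemmas. Theorems~\ref{parallel} and~\ref{volume} are proved in Section~\ref{sec-parallel}, and the two lemmas in Section~\ref{sec-lemmas}.

\section{Proof of the Main Result}\label{sec-main}

For $0<\eps\le1$, consider the following union of pairwise disjoint Lagrangian planes in $\R^4$:
\[
\Lambda_\eps=\{x_1\in2\eps^2\Z,\ x_2\in\eps\Z\}\ \cup\ \{x_1\in\eps^2(2\Z+1),\ y_2\in\eps\Z\}.
\]
Part (i) rests on two lemmas, which are proved in Section~\ref{sec-lemmas}.

\begin{lemma}\label{lem-sheaf}
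If $B^{2n}(r)\semb\{|y_1|<1\}\setminus(\Lambda_\eps\times\C^{n-2})$, then $r^2\le24\eps^2$.
\end{lemma}

\begin{lemma}\label{lem-tilt}
There is a union $\Sigma'\subset\R^4$ of at most $9\eps^{-3}$ pairwise disjoint symplectic planes such that $B^4(\frac14)\setminus\Sigma'\semb B^4(1)\setminus\Lambda_\eps$.
\end{lemma}

\begin{proof}[{\bf Proof of Theorem~\ref{main}(i)}]
Take $\eps=\delta/20$ and $\Sigma=(4\Sigma')\times\C^{n-2}$. This set consists of at most $72000\,\delta^{-3}$ hyperplanes. Multiply the embedding of Lemma~\ref{lem-tilt} by the identity of $\C^{n-2}$. Lemma~\ref{lem-sheaf} and rescaling then give
\[
\gw(B^{2n}(1)\setminus\Sigma)\le16\cdot24\,\pi\eps^2<\pi\delta^2.\qedhere
\]
\end{proof}

For part (ii) we need some linear algebra. Let $E\subset\C^m$ be a linear hyperplane of K\"ahler angle $\kappa>0$, and put $\kappa'=\sqrt{1-\kappa^2}$. In suitable unitary coordinates, the orthogonal projection onto $E^\perp\simeq\R^2$ is
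\begin{equation}\label{normal-form}
P=(x_1,\ \kappa y_1+\kappa'x_2).
\end{equation}
(If $m=1$, then $\kappa=1$ and $P$ is the identity.) This formula gives the following facts.
\begin{enumerate}
\item[(P1)] The Poisson bracket of the two components of $P$ equals $\kappa$.
\item[(P2)] On the symplectic complement $E^\omega=iE^\perp$, the form $\omega$ is $\kappa$ times the Euclidean area form, and $P$ multiplies lengths by $\kappa$.
\item[(P3)] The ellipsoid $E\cap B^{2m}(\rho)$ contains a symplectic $(2m-2)$-ball of radius $\rho\sqrt\kappa$.
\end{enumerate}
We also use two elementary embeddings. The ellipsoid
\[
Y(a,b)=\{|x|^2/a^2+|y|^2/b^2<1\}
\]
is a symplectic image of the ball of radius $\sqrt{ab}$. A disc or a rectangle with finitely many points removed contains symplectic discs of every smaller area.

\begin{proof}[{\bf Proof of Theorem~\ref{main}(ii)}]
Let $E_1,\dots,E_N$ be the hyperplanes, with $N\ge1$, and set $r=\frac1{10}N^{-1/3}$. Then $r\le\frac1{10}$ and $Nr^3=10^{-3}$. Since $\delta\le r/10$, it suffices to embed a ball of radius $r/10$.

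Let $\nu_i$ be the linear $2$-plane normal to $E_i$. Disjoint hyperplanes are not transverse, so $\nu_i\cap\nu_j\ne0$ for all $i,j$. It follows that \emph{either all the $\nu_i$ contain a common line, or they all lie in a common $3$-space}. Indeed, suppose $\nu_1\cap\nu_2$ is a line $l$. Any $\nu_i$ not containing $l$ meets $\nu_1$ and $\nu_2$ in different lines, and so lies in $\nu_1+\nu_2$. If such a $\nu_i$ exists, then every $\nu_j\supset l$ meets it outside $l$, and so also lies in $\nu_1+\nu_2$.

Write points of $\C^n$ as $(t,h,z)$, where $t=x_1$, $h=y_1$ and $z\in\C^{n-1}$. For $t_0\in[-\frac14,\frac14]$, let
\[
R=\{|t-t_0|<r^2,\ |h|<\tfrac14\},
\]
a rectangle of area $r^2$. Given a Hamiltonian $G_t$ on $\C^{n-1}$, let $\phi_t$ be its flow, with $\phi_{t_0}=\mathrm{Id}$ and the convention $\iota_{X_G}\omega=dG$. Then
\begin{equation}\label{suspension}
\Psi(t,h,z)=\big(t,\ h-G_t(\phi_t z),\ \phi_tz\big)
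\end{equation}
is a symplectic embedding.

\medskip
\noindent{\it Case 1: the $\nu_i$ contain a common line.}
After a unitary map this line is the $t$-axis. As $E_i$ is symplectic, it has the form
\[
E_i=\{t=t_i,\ h=\langle b_i,z\rangle+d_i\}.
\]
By disjointness, $t_i=t_j$ implies $b_i=b_j$. Call $E_i$ \emph{steep} if $|b_i|\ge1/(4r)$.

By averaging, we can choose $t_0$ so that at most $4Nr^2$ indices satisfy $|t_i-t_0|<r^2$. For $|z_0|\le\frac14$, the box
\[
Q=\{|t-t_0|<r^2,\ |h|<\tfrac12,\ |z-z_0|<r\}
\]
lies in $B^{2n}(1)$. If a steep $E_i$ meets $Q$, then $|t_i-t_0|<r^2$ and
\[
|\langle b_i,z_0\rangle+d_i|\le\tfrac12+r|b_i|\le3r|b_i|.
\]
So $z_0$ lies in a slab of width $6r$ determined by $E_i$. These slabs have total width at most $24Nr^3<\frac12$. By Bang's theorem~\cite{bang}, slabs covering a ball have total width at least its diameter. Hence we can choose $z_0$ so that $Q$ meets no steep hyperplane.

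Choose a smooth curve $b(t)$ with $|b(t)|\le1/(4r)$ and with $b(t_i)=b_i$ for all non-steep $E_i$. Let $G_t(z)=-\langle b(t),z-z_0\rangle$. For $|t-t_0|<r^2$, the map $\phi_t$ is a translation of length at most $r/4$. Therefore~\eqref{suspension} maps $R\times\{|z-z_0|<r/2\}$ into $Q$. The preimage of a non-steep $E_i$ is
\[
\{t=t_i,\ h=d_i+\langle b_i,z_0\rangle\}.
\]
Thus the product of a finitely punctured copy of $R$ with $B^{2n-2}(r/2)$ embeds into $B^{2n}(1)\setminus\Sigma$. This product contains a symplectic ball of radius $r/2$.

\medskip
\noindent{\it Case 2: the $\nu_i$ lie in a $3$-space $W$.}
After a unitary map, the $t$-axis lies in the kernel of $\omega|_W$. Then $W$ is the sum of the $t$-axis and a plane in $\C^{n-1}$. Let $E\subset\C^{n-1}$ be the orthogonal complement of this plane, and let $\kappa$ be its K\"ahler angle. Since $\omega|_{\nu_i}\neq0$, we have $\kappa>0$, and no $\nu_i$ contains the $t$-axis. With $P\colon\C^{n-1}\to\R^2$ as in~\eqref{normal-form}, it follows that
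\[
E_i=\{Pz=\gamma_i(t)\},\qquad \gamma_i(t)=d_i+tb_i .
\]
Disjointness means that the points $\gamma_i(t)$ are distinct for every $t$.

Suppose first that $\kappa\le r$. The orthogonal projection $\Pi=(t,P)$ onto $W$ satisfies $|\Pi(x,y)|\le|x|+\kappa|y|$, and it maps each $E_i$ to a line. Inside the ball of radius $\frac12$ in $W$, the $2r^{3/2}$-neighborhoods of these lines cover a volume of at most $4\pi Nr^3<\pi/6$. Pick a point $p_0$ of this ball which is not covered. On $Y(r^{3/2},r^{1/2})$ we have $|\Pi|<2r^{3/2}$. Hence $p_0+Y(r^{3/2},r^{1/2})$ is a symplectic ball of radius $r$ in $B^{2n}(1)\setminus\Sigma$.

Suppose now that $\kappa>r$, and call $E_i$ \emph{steep} if $|b_i|\ge1/(12r)$. We look for $(t_0,w_0)\in[-\frac14,\frac14]\times B^2(\frac14)$ such that
\begin{equation}\label{avoid}
|\gamma_i(t)-w_0|>r\quad\text{whenever $E_i$ is steep and }|t-t_0|\le r^2 .
\end{equation}
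If~\eqref{avoid} fails for a given $i$, then $w_0$ lies in a strip which meets $B^2(\frac14)$ in area at most $r$. For each such $w_0$, the number $t_0$ lies in an interval of length at most $2r/|b_i|+2r^2\le26r^2$. The excluded set therefore has volume at most $26Nr^3<\pi/32$, and a pair satisfying~\eqref{avoid} exists.

Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, with $|\chi'|\le2$. Summing over the non-steep hyperplanes, set
\[
H_t(w)=\sum_i\chi\big(|w-\gamma_i(t)|/\mu\big)\det\big(b_i,\,w-\gamma_i(t)\big),\qquad G_t=\kappa^{-1}H_t\circ P .
\]
Take $\mu>0$ so small that, for $|t-t_0|\le r^2$, the summands have disjoint supports and $|G_t|\le\frac14$. Then $|\nabla H_t|\le1/(4r)$, and the non-steep $\gamma_i$ are trajectories of $H_t$. By (P1), $P$ intertwines the flow $\phi_t$ of $G_t$ with the flow of $H_t$. Consequently,
\[
|P\phi_tz-Pz|\le\frac r4,\qquad|\phi_tz-z|\le\frac r{4\kappa}\le\frac14 .
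\]

Let $z_0\in E^\perp$ satisfy $Pz_0=w_0$, and put
\[
D=E^\omega\cap B^{2n-2}\big(\tfrac r{8\kappa}\big),\qquad D'=E\cap B^{2n-2}\big(\tfrac18\big).
\]
The set $R\times(z_0+D+D')$ is the symplectic product $R\times D\times D'$. On its image under~\eqref{suspension} we have $|t|\le0.26$, $|h|\le\frac12$ and $|z|\le\frac34$, so the image lies in $B^{2n}(1)$. By (P2) we also have $|Pz-w_0|<r$ there, so the image misses the steep hyperplanes. The preimage of a non-steep $E_i$ is $\{Pz=\gamma_i(t_0)\}$, which removes at most one point from the factor $D$. By (P2) the area of $D$ is at least $\pi r^2/64$, and by (P3) the set $D'$ contains a symplectic ball of radius $\sqrt\kappa/8\ge r/8$. Hence the punctured product contains a symplectic ball of radius $r/10$.
\end{proof}

\section{Parallel Hyperplanes}\label{sec-parallel}

Let $E\subset\C^n$ be a linear hyperplane of K\"ahler angle $\kappa>0$ in the normal form~\eqref{normal-form}. In the orthonormal coordinates
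\[
u_1=\kappa x_2-\kappa'y_1,\qquad u_2=y_2,\qquad (u_3,u_4)=P,\qquad z_3,\dots,z_n
\]
we have $E=\{u_3=u_4=0\}$ and
\begin{equation}\label{omega-u}
\begin{split}
\omega={}&\kappa\,(du_1\wedge du_2+du_3\wedge du_4)\\
&+\kappa'(du_1\wedge du_3-du_2\wedge du_4)+\sum_{j\ge3}dx_j\wedge dy_j .
\end{split}
\end{equation}

The upper bounds come from the embedding of~\cite{HHO}, with its parameters kept explicit. Identify $E^\omega$ isometrically with $\R^2$, and for $\ell>0$ let $\Sigma_\ell=E+\ell\Z^2$. Let $L>1$. By~\cite[Lemma~2.1]{HHO}, there is an embedding $\varphi$ of $\R^2\setminus\ell\Z^2$ into itself which divides area by $L^2$ and preserves each square of side $\ell$ centered at a lattice point. Thus $\mathrm{Id}_E\times\varphi$ gives
\begin{equation}\label{inflate}
B^{2n}(1)\setminus\Sigma_\ell\ \semb\ X:=\big(B^{2n}(1+\sqrt2\,\ell),\ \omega|_E\oplus L^2\omega|_{E^\omega}\big).
\end{equation}
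The target is linearly symplectomorphic to an ellipsoid. In $X$, the Poisson bracket of $u_1$ and $u_2$ has the form $\kappa^{-1}+L^{-2}b$ with $b$ independent of $L$, and it equals $\kappa$ when $L=1$. It is therefore at least $(1-L^{-2})/\kappa$. Since $u_1^2+u_2^2<(1+\sqrt2\,\ell)^2$ on $X$, we get
\begin{equation}\label{size}
\overline c(X)\le\frac{\pi\kappa(1+\sqrt2\,\ell)^2}{1-L^{-2}},\qquad
\vol X=L^2(1+\sqrt2\,\ell)^{2n}\vol B^{2n}(1).
\end{equation}

For the lower bound $\pi\kappa$ we adapt the radial deformation used for complex hyperplanes in~\cite[Proposition~1.6]{HHO} (cf.~\cite{MP}). We apply it to a complex structure which $\omega$ only tames, and we leave the anti-invariant part of $\omega$ unchanged, an idea also found in~\cite{EV}.

\begin{proof}[{\bf Proof of Theorem~\ref{parallel}}]
Take $\ell=3/(\kappa\sqrt N)$. By (P2), $P(\Sigma_\ell)$ is a square lattice of side $3/\sqrt N$. It has at most $N$ points in $B^2(1)$, so at most $N$ hyperplanes of $\Sigma_\ell$ meet the ball. Letting $L\to\infty$ in~\eqref{inflate} and~\eqref{size} proves the upper bound.

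Next, let $\Sigma$ be any union of at most $N$ translates of $E$. We show that $\gw(B^{2n}(1)\setminus\Sigma)\ge\pi\kappa$. Passing to a slightly smaller ball with a nearby center, we may assume that $0\notin\Sigma$. Let $J$ be the orthogonal complex structure with complex coordinates $u_1+iu_2,\ u_3+iu_4,\ z_3,\dots,z_n$, and let $\omega_J$ be its K\"ahler form. Then $\Sigma$ is a $J$-complex submanifold. The term with coefficient $\kappa'$ in~\eqref{omega-u} vanishes on every pair $(v,Jv)$, so
\[
(\omega-\kappa\omega_J)(v,Jv)\ge0 .
\]

Fix $\rho<1$. Let $g_s$, $s\geq0$, be the flow of a rotation invariant radial vector field which is compactly supported in $B^{2n}(1)$ and equals $p\mapsto p$ on $B^{2n}(\rho)$. At $p\ne0$, the differential $dg_s$ multiplies $p$ by some $a>0$ and $p^\perp$ by some $b>0$. Write $v=v'+v''$, with $v'$ in the span of $p,Jp$ and $v''$ orthogonal to it. Then
\[
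g_s^*\omega_J(v,Jv)=ab|v'|^2+b^2|v''|^2 .
\]
Hence all the forms
\[
\omega_s=(\omega-\kappa\omega_J)+\kappa\,g_s^*\omega_J
\]
tame $J$. In particular they are symplectic, and $\Sigma$ is symplectic for each of them.

We have $\omega_0=\omega$ and $\partial_s\omega_s=d\alpha_s$, with $\alpha_s$ compactly supported in the ball. Choose a smooth family of compactly supported functions $f_s$, vanishing on $\Sigma$, such that $df_s=\alpha_s$ on the $\omega_s$-orthogonal complement of $T\Sigma$. The vector field defined by $\iota_{V_s}\omega_s=df_s-\alpha_s$ is tangent to $\Sigma$. By Moser's argument, $(B^{2n}(1)\setminus\Sigma,\omega)$ is symplectomorphic to $(B^{2n}(1)\setminus\Sigma,\omega_s)$. For large $s$, the latter contains
\[
\big(B^{2n}(e^{-s}\rho),\omega_s\big)\ \simeq\ \big(B^{2n}(\rho),\ \kappa\omega_J+e^{-2s}(\omega-\kappa\omega_J)\big).
\]
The Gromov width of this ellipsoid tends to $\pi\kappa\rho^2$ as $s\to\infty$. Letting $\rho\to1$ gives the bound $\pi\kappa$.

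It remains to prove the bound $\pi/(12\sqrt N)$, for which we may now assume that $\kappa\le d:=1/(3\sqrt N)$. Since $N$ discs of radius $d$ cannot cover $B^2(\frac12)$, there is $p_0\in E^\perp$ with $|p_0|<\frac12$ at distance at least $d$ from $\Sigma$. On $Y(\frac d2,\frac12)$ we have $|P|\le|x|+\kappa|y|<d$. So $p_0+Y(\frac d2,\frac12)$ lies in $B^{2n}(1)\setminus\Sigma$, and its capacity is $\pi d/4$, as required.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{volume}}]
We use two known results. By Schlenk~\cite[Theorem~3]{schlenk}, a connected symplectic manifold of finite volume contains symplectic ellipsoids filling an arbitrarily large fraction of its volume. By Buse and Hind~\cite[Theorem~1.1]{BH}, for every ellipsoid $X_0$ there is a constant $S$ such that every ellipsoid $\{\sum\pi|z_j|^2/a_j<1\}$ of smaller volume, with $a_1\le\dots\le a_n$ and $a_n/a_1>S$, embeds symplectically into $X_0$.

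After shrinking $M$ we may assume that its volume is finite. Choose an ellipsoid $X_0\semb M$ with $\vol X_0>\vol B^{2n}(1)$. By~\eqref{size}, we can fix $L>1$ and $\ell>0$ so that $\vol X<\vol X_0$, independently of $\kappa$. As $\kappa\to0$, the volume of $X$ stays constant, while $a_1=\overline c(X)\to0$. Hence $a_n/a_1\to\infty$, and for small $\kappa$
\[
B^{2n}(1)\setminus\Sigma_\ell\semb X\semb X_0\semb M .
\]
Only finitely many hyperplanes of $\Sigma_\ell$ meet the ball, and the theorem follows.
\end{proof}

\section{Proofs of the Technical Lemmas}\label{sec-lemmas}

The proof of Lemma~\ref{lem-sheaf} uses the sheaf method of Tamarkin~\cite{tamarkin}. Measuring a ball by the morphisms $\tau_c$ below follows Guillermou's proof of non-squeezing~\cite{guillermou}, and estimates of the type (S4) appear in~\cite{GS,AI}. We first list the facts that we need.

Fix a field $\mathbf k$, and write $(x,s;\xi,\sigma)$ for the points of $T^*(\R^d\times\R)$. Let $\cD_d$ be the full subcategory of the bounded derived category of sheaves of $\mathbf k$-vector spaces on $\R^d\times\R$ formed by the compactly supported objects $\cF$ such that every nonzero covector in the microsupport $\mathrm{SS}(\cF)$ has $\sigma>0$. The \emph{reduced microsupport} of $\cF$ is the compact set
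\[
\RS(\cF)=\{(x,y)=(x,\xi/\sigma):(x,s;\xi,\sigma)\in\mathrm{SS}(\cF),\ \sigma>0\}\subset\R^{2d}.
\]
Let $T_c$ denote the translation $(x,s)\mapsto(x,s+c)$, and also the direct image under it.

\begin{enumerate}
\item[(S1)] For $c\ge0$ there are morphisms $\tau_c(\cF)\colon\cF\to T_c\cF$, natural in $\cF$, with $\tau_{a+b}=T_a\tau_b\circ\tau_a$. They commute with restriction to slices $\{x_1=a\}$. See~\cite{GS}.

\item[(S2)] Every compactly supported Hamiltonian diffeomorphism $\phi$ of $\R^{2d}$ gives an autoequivalence $K_\phi$ of $\cD_d$ which commutes with $T_c$ and $\tau_c$ and satisfies $\RS(K_\phi\cF)=\phi(\RS(\cF))$. This is the quantization theorem of~\cite{GKS}; see also~\cite{GS,guillermou}.

\item[(S3)] The restriction of $\cF\in\cD_d$ to $\{x_1=a\}$ is non-characteristic. It therefore lies in $\cD_{d-1}$, and its reduced microsupport is contained in the projection of $\RS(\cF)\cap\{x_1=a\}$ to $\R^{2d-2}$. See~\cite[Proposition~5.4.13]{KS}.

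\item[(S4)] Suppose $\RS(\cF)\subset\{a\le y_i\le b\}$, where $a<b$. For points of $\R^d\times\R$, write $p\preceq p'$ if $p'-p$ lies in the cone
\[
\gamma=\{u\,\partial_{x_i}+v\,\partial_s:\ v+au\le0,\ v+bu\le0\}.
\]
Then continuous maps $f,g$ into $\R^d\times\R$ with $f\preceq g$ pointwise give a morphism $f^{-1}\cF\to g^{-1}\cF$. These morphisms are transitive, and for $g=T_{-c}\circ f$ the morphism is $f^{-1}\tau_c(\cF)$.
\end{enumerate}

Fact (S4) is a form of the microlocal cut-off lemma~\cite[Proposition~5.2.3]{KS}. That lemma says that $\cF$ is pulled back from the coarser topology formed by the open sets $U$ with $U+\gamma=U$. Any such set containing $p$ contains every $p'\succeq p$, and the morphisms in (S4) are the resulting specialization maps.

\begin{proof}[{\bf Proof of Lemma~\ref{lem-sheaf}}]
The map which divides $x_1$ by $\eps^2$, fixes $y_1$, and divides $z_2,\dots,z_n$ by $\eps$ rescales $\omega$ by $\eps^{-2}$. So we may assume $\eps=1$. Let $\Omega=\{|y_1|<1\}\setminus(\Lambda_1\times\C^{n-2})$. In the first three steps we prove that
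\begin{equation}\label{torsion}
\cF\in\cD_n,\quad\RS(\cF)\subset\Omega\qquad\Longrightarrow\qquad\tau_{16}(\cF)=0 .
\end{equation}
When composing morphisms, we omit the functors $T_c$ applied to them.

\medskip
\noindent{\it Step 1: columns and rows.}
Fix $m\in\Z$. Let $\cA$ and $\cB$ be the restrictions of $\cF$ to $\{x_1=2m\}$ and $\{x_1=2m+1\}$. We regard them as objects of $\cD_{n-1}$, in the coordinates $x'=(x_2,\dots,x_n)$ and $s$. By (S3), $\RS(\cA)$ avoids $\{x_2\in\Z\}$ and $\RS(\cB)$ avoids $\{y_2\in\Z\}$.

Near $\{x_2\in\Z\}$ the microsupport of $\cA$ lies in the zero section. The cohomology sheaves of $\cA$ are thus locally constant there, and they vanish because the support is compact. So $\cA$ is a finite direct sum
\[
\cA=\bigoplus_j\cA_j,\qquad\operatorname{supp}\cA_j\subset\{j<x_2<j+1\}.
\]
Now choose $\phi$ as in (S2) which equals the rotation $(x_2,y_2)\mapsto(y_2,-x_2)$ on a ball containing $\RS(\cB)$. The same argument splits $K_\phi\cB$ into summands supported in the disjoint slabs $\{k<x_2<k+1\}$. Applying $K_\phi^{-1}$, we get a finite direct sum $\cB=\bigoplus_k\cB_k$ with
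\begin{equation}\label{rows}
\RS(\cB_k)\subset\{k<y_2<k+1\},\qquad
\operatorname{Hom}(\cB_k,T_c\cB_l)=0\quad(k\ne l,\ c\in\R).
\end{equation}

\medskip
\noindent{\it Step 2: $\tau_6(\cA)=0$.}
Apply (S4) to $\cF$ with $-1\le y_1\le1$. Since
\[
(2m,x',s)\preceq(2m+1,x',s-1)\preceq(2m,x',s-2),
\]
the morphism $\tau_2(\cA)$ factors as $\cA\to T_1\cB\to T_2\cA$. Fix $j$. Taking components, we obtain $\alpha_k\colon\cA_j\to T_1\cB_k$ and $\beta_k\colon\cB_k\to T_1\cA_j$ with $\tau_2(\cA_j)=\sum_k\beta_k\alpha_k$. By~\eqref{rows}, $\alpha_l\beta_k=0$ for $k\ne l$. Put $e_k=\alpha_k\beta_k\colon\cB_k\to T_2\cB_k$. Then $\tau_4(\cA_j)=\sum_k\beta_ke_k\alpha_k$, and by naturality
\begin{equation}\label{six}
\tau_6(\cA_j)=\sum_k\beta_k\,(\tau_1e_k\tau_1)\,\alpha_k .
\end{equation}

Let $S=\{j\le x_2\le j+1\}$ and $S_0=\{x_2=j\}$. We claim that each $\tau_1e_k\tau_1$ restricts to zero on $S$. Consider the retraction
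\[
q\colon S\to S_0,\qquad q(x_2,x_3,\dots,x_n,s)=\big(j,x_3,\dots,x_n,\,s+k(x_2-j)\big).
\]
For the order in (S4) given by $k\le y_2\le k+1$, we have $p\preceq q(p)\preceq T_{-1}(p)$ for all $p\in S$. Hence $\tau_1(\cB_k)|_S$ factors as
\[
\cB_k|_S\xrightarrow{\ \theta\ }q^{-1}(\cB_k|_{S_0})\xrightarrow{\ \theta'\ }T_1\cB_k|_S .
\]
Thus $\tau_1e_k\tau_1=\theta'(\theta e_k\theta')\theta$ on $S$. As $q$ commutes with $T_c$, the middle factor is a morphism
\[
\theta e_k\theta'\colon\ q^{-1}(\cB_k|_{S_0})\to q^{-1}(T_3\cB_k|_{S_0}).
\]
The map $q$ is a trivial bundle with fiber $[0,1]$, so $q^{-1}$ is fully faithful~\cite[\S2.7]{KS}. The middle factor is therefore the pullback of its restriction to $S_0$. This restriction is zero, because $e_k$ factors through $T_1\cA_j$, which vanishes on $S_0$. This proves the claim.

By~\eqref{six}, $\tau_6(\cA_j)$ restricts to zero on $S$. Its source and target are supported in the closed set $S$, so $\tau_6(\cA_j)=0$. Summing over $j$ gives $\tau_6(\cA)=0$.

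\medskip
\noindent{\it Step 3: from the slices to $\cF$.}
On the slab $\{|x_1-2m|\le1\}$ we have
\[
(x_1,x',s)\preceq(2m,x',s-1)\preceq(2m,x',s-7)\preceq(x_1,x',s-8).
\]
By (S4), the restriction of $\tau_8(\cF)$ to this slab factors through a pullback of $\tau_6(\cA)$, so it is zero. This holds for every $m$. Hence $\tau_8(\cF)$ restricts to zero on the closed set $C=\{x_1\in2\Z+1\}$, and also on its complement $U$, since each is a disjoint union of pieces lying in single slabs.

Consider the distinguished triangle $\cF_U\to\cF\to\cF_C\xrightarrow{+1}$. The composition $\cF\to T_8\cF\to T_8\cF_C$ vanishes, so $\tau_8(\cF)$ factors through $T_8\cF_U$. The composition $T_8\cF_U\to T_8\cF\to T_{16}\cF$ vanishes as well. This proves~\eqref{torsion}.

\medskip
\noindent{\it Step 4: the sheaf of a ball.}
Suppose $B^{2n}(r)\semb\Omega$, and let $\rho<r$. By the extension after restriction principle, there is a compactly supported Hamiltonian diffeomorphism $\phi$ of $\R^{2n}$ taking the closed ball of radius $\rho$ into $\Omega$. Define the $C^1$ function
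\[
f(x)=\tfrac1{3\rho}\max\{\rho^2-|x|^2,0\}^{3/2},
\]
and let $\cF_0$ be the constant sheaf on $\{-f(x)\le s<f(x)\}$, extended by zero. It is the kernel of the surjection $\mathbf k_{\{s\ge-f\}}\to\mathbf k_{\{s\ge f\}}$. So $\cF_0\in\cD_n$ and
\[
\RS(\cF_0)\subset\{(x,\pm\nabla f(x)):|x|\le\rho\}\subset\{|x|^2+|y|^2\le\rho^2\}.
\]
Restricting to $\{x=0\}$ shows that $\tau_c(\cF_0)\ne0$ for $c<2f(0)=\frac23\rho^2$. By (S2), the same is true of $K_\phi\cF_0$, whose reduced microsupport lies in $\Omega$. Now~\eqref{torsion} gives $\frac23\rho^2\le16$, and letting $\rho\to r$ completes the proof.
\end{proof}

For a single plane, an embedding of a symplectic complement into a Lagrangian complement was constructed in~\cite[Theorem~2.4]{HHO2}. We use a different map, which is close to the identity away from the plane and so can be applied to many planes at once.

\begin{proof}[{\bf Proof of Lemma~\ref{lem-tilt}}]
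We begin with the Lagrangian plane $L=\{x_1=x_2=0\}$. For small $\eta>0$, put $u=x_1$ and $v=x_2-\eta y_1$. The plane $E^\eta=\{u=v=0\}$ is symplectic. Its symplectic complement is spanned by $\partial_{y_1}$ and $\eta\partial_{x_1}+\partial_{y_2}$, and $(u,v)$ are linear coordinates on this complement. Define $\lambda>0$ on $\R^4\setminus E^\eta$ by
\[
(1+\lambda)^2(u^2+v^2)=u^2+v^2+\eta^2/4 .
\]
The map $(u,v)\mapsto(1+\lambda)(u,v)$ preserves area. Its product with the identity of $E^\eta$ is therefore a symplectic embedding of $\R^4\setminus E^\eta$, given by
\[
(x_1,x_2,y_1,y_2)\mapsto(x_1+\lambda u,\ x_2,\ y_1-\lambda v/\eta,\ y_2+\lambda u/\eta).
\]
Follow it by the symplectic shear $(x_1,x_2)\mapsto(x_1-\frac\eta2y_2,\ x_2-\frac\eta2y_1)$. The resulting embedding $\psi(x,y)=(\tilde x,\tilde y)$ is
\begin{align*}
\tilde x&=\big(1+\tfrac\lambda2\big)(u,v)+\tfrac\eta2(-y_2,y_1)
=x+\tfrac\lambda2(u,v)-\tfrac\eta2(y_2,y_1),\\
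\tilde y&=y+\tfrac\lambda\eta(-v,u).
\end{align*}
Since $\lambda\sqrt{u^2+v^2}\le\eta/2<(1+\lambda)\sqrt{u^2+v^2}$, it has the following properties.
\begin{enumerate}
\item[(a)] If $|y|\le\frac12$, then $|\tilde x-x|\le\eta/2$ and $|\tilde y-y|\le\frac12$.
\item[(b)] If $|y|\le\frac12$, then $\psi(x,y)\notin L$. Indeed, $\tilde x=0$ would give $\eta|y|=(2+\lambda)\sqrt{u^2+v^2}>\eta/2$.
\item[(c)] As $\eta\to0$, the map $\psi$ converges smoothly to the identity on compact subsets of $\R^4\setminus L$, because there $\lambda$ and its derivatives are $O(\eta^2)$.
\end{enumerate}

Let $L_1,\dots,L_N$ be the planes of $\Lambda_\eps$ which meet $B^4(1)$. Then
\[
N\le(2\eps^{-2}+1)(2\eps^{-1}+1)\le9\eps^{-3}.
\]
Each $L_i$ is the image of $L$ under a translation in $x$, followed for the second family by a quarter turn of the $z_2$-plane. Transporting $E^\eta$ and $\psi$ by this isometry gives a symplectic plane $E_i$ and a symplectic embedding $\psi_i$ of $\R^4\setminus E_i$. Properties (a) and (b) apply to $\psi_i$ on $B^4(\frac14)\setminus E_i$, since $|y|$ becomes the length of the component parallel to $L_i$. Two of the $E_i$ either lie in different levels of $x_1$, or are distinct and parallel. So they are pairwise disjoint. Let $\Sigma'$ be their union.

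Choose $d>0$, independent of $\eta$, so that the compact convex sets
\[
V_i=\{p:|p|\le1,\ \operatorname{dist}(p,L_i)\le d\}
\]
are pairwise disjoint. For $j\ne i$ and small $\eta$, property (c) shows that on a convex neighborhood of $V_j$ the map $\psi_i$ has a $C^2$-small generating function. Cutting off these functions gives a symplectomorphism $\vartheta_i$ of $\R^4$ which equals $\psi_i$ on each $V_j$ with $j\ne i$, is the identity on $V_i$, and tends uniformly to the identity as $\eta\to0$. Then $\chi_i=\vartheta_i^{-1}\circ\psi_i$ is a symplectic embedding of $\R^4\setminus E_i$ which fixes $V_j$ pointwise for all $j\neq i$.

We claim that for small $\eta$ the composition $\chi_N\circ\dots\circ\chi_1$ is defined on $B^4(\frac14)\setminus\Sigma'$ and takes values in $B^4(1)\setminus\Lambda_\eps$. Let $p\in B^4(\frac14)\setminus\Sigma'$.

If $p$ has distance at least $d/2$ from every $L_i$, then by (c) each of the $N$ maps moves it by an amount which tends to zero with $\eta$, uniformly in $p$. So its image stays in $B^4(1)$ and off all the $L_i$.

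Otherwise $\operatorname{dist}(p,L_i)<d/2$ for some $i$. Then $p\in V_i$, so $\chi_1,\dots,\chi_{i-1}$ fix $p$. By (a) and (b), the point $\psi_i(p)$ lies in $(V_i\cap B^4(1))\setminus L_i$. It therefore equals $\chi_i(p)$, and it is fixed by $\chi_{i+1},\dots,\chi_N$.

This proves the claim, and the composition is the required symplectic embedding.
\end{proof}

\end{document}
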